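# The stochastic sea of the standard map: area, ergodicity and Chirikov's formula, with and without noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently large $K$, the standard map has a Bernoulli ergodic component whose complement has area $O(K^{-2})$. This order is optimal. The Lyapunov exponent of the component and the metric entropy of the map both equal $\log(K/2)+O(K^{-2}\log^3K)$, which proves Chirikov's formula. The same formula holds for the mean exponent under arbitrary additive noise, with no condition on its size or law.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and let $m$ be normalized area on $\mathbb T^2$. In the coordinates $(q,q')=(x,x-y)$, the standard map $(x,y)\mapsto(x+y+K\sin x,\ y+K\sin x)$ becomes
$$f(q,q')=(\phi(q)-q',\,q),\qquad \phi(q)=2q+K\sin q .$$
For $a\in\mathbb R$ put $f_a=f+(a,0)$. For a real sequence $\omega$ put $f^n_\omega=f_{\omega_{n-1}}\circ\dots\circ f_{\omega_0}$.

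The picture going back to Chirikov [Ch] is that, for large $K$, the torus consists of one ergodic "stochastic sea" with Lyapunov exponent close to $\log(K/2)$, together with a very small remainder containing the elliptic islands. We prove this.

**Theorem A.** There are absolute constants $K_0,C$ such that the following hold for every $K\ge K_0$.

1. There is an $f$-invariant set $\Lambda_K$ with $m(\Lambda_K)\ge1-CK^{-2}$ on which $f$ is Bernoulli with respect to normalized area.
2. The metric entropy $h_m(f)$ and the Lyapunov exponent on $\Lambda_K$ both differ from $\log(K/2)$ by at most $CK^{-2}\log^3K$.
3. If $K=\sqrt{4\pi^2n^2+1}$ with $n\in\mathbb N$, then $1-m(\Lambda_K)\ge C^{-1}K^{-2}$.

**Theorem B.** For $K\ge K_0$, every sequence $\omega$ and every $n\ge C\log K$,
$$m\{\|Df^n_\omega\|<K^{0.9n}\}\le CK^{-2},\tag{1.1}$$
$$\Big|\frac1n\int\log\|Df_\omega^n\|\,dm-\log\frac K2\Big|\le C\,\frac{\log^3K}{K^2}+C\,\frac{\log^2K+\log n}{n}.\tag{1.2}$$

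**Corollary C.** For $K\ge K_0$ and any stationary noise $\omega$, independent of the initial point, the mean Lyapunov exponent is within $CK^{-2}\log^3K$ of $\log(K/2)$. For independent noise uniform on $[-\varepsilon,\varepsilon]$, the exponent itself satisfies this bound almost surely, for every $\varepsilon>0$.

The corollary follows from (1.2), Kingman's theorem, and the almost sure constancy of the exponent for uniform noise [BXY].

### Previous results

*With noise.* Blumenthal, Xue and Young [BXY] proved that the exponent is at least $(1-o(1))\log K$ for uniform noise of amplitude at least $\exp(-K^{1-\beta})$, for fixed $\beta>0$. Under a condition on $K$ they reach $\exp(-K^{2-\beta})$. Tenaglia [Te], the starting point of this work, constructed horseshoes along typical orbits for noise of amplitude $K^{-\delta}$, for the variant of $f$ without the term $2q$.

*Without noise.* Duarte [Du] found abundant elliptic points for generic large $K$. Gorodetski [Go] found transitive sets of Hausdorff dimension two for generic large $K$. In September 2026, OpenAI [OA] proved Sinai's conjecture that $h_m(f)>0$ for large $K$, and deduced that some hyperbolic ergodic component has positive area. In November 2026, Slijepčević [Sl] proved
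$$\log(K+4)-2^{430}\le h_m(f)\le\log(K+4)$$
for large $K$. He also showed that, for $c<1$, the points with exponent below $c\log K$ have area $O(1/\log K)$.

Theorem A replaces the bounded error in the entropy by one that tends to zero. It replaces $1/\log K$ by the optimal $K^{-2}$. It also shows that a single component carries this area, whereas the results above do not bound the size of any component from below. Corollary C removes the lower bound on the noise.

The threshold $K_0$ is very large. The proof uses the linear term of $\phi$, so it does not cover the variant in [Te].

### Method

We take three ideas from [OA], as also developed in [Sl]: measuring the deficit from maximal growth, showing that two fast stretches rarely cancel, and decoupling the two sides of a hyperbolic stretch. We use no result of those papers as an input. Section 3 follows their scheme for cancellations, with good indices, matched scales and a cubic relation. It improves their bound $Ce^{-\gamma n}$ to $K^{-\gamma n}$ and allows every $\omega$.

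The main new step is Proposition 5.3. It decouples the *entire* past from the *entire* future across a hyperbolic stretch of *bounded* length. Points with a good future fill whole leaves of a Lipschitz foliation. Hence so do points with a bad future, however late the failure occurs. This gives a closed inequality, essentially $e_{2N}\le C(K^{-3/2}+e_N^2)$, for the density $e_N$ of bad times up to scale $N$.

## 2. Preliminaries

Fix $\omega\in\mathbb R^{\mathbb Z}$. Orbits are the sequences with
$$q_{i+1}+q_{i-1}=\phi(q_i)+\omega_i\pmod{2\pi}.$$
We write $\mathbb P,\mathbb E$ for area and expectation over the initial point. Every pair $(q_i,q_{i-1})$ is uniformly distributed on $\mathbb T^2$. Throughout, $K$ is sufficiently large. The constants $C$ and $O(\cdot)$ are absolute, and $o(1)$ refers to $K\to\infty$, uniformly in everything else.

Put $M=K+3$ and $v_i=2+K\cos q_i$. A *solution* is a sequence with $u_{i+1}+u_{i-1}=v_iu_i$. Let $T_{a,b}\in SL_2(\mathbb R)$ send $(u_a,u_{a-1})$ to $(u_b,u_{b-1})$, so that $T_{0,n}=Df^n_\omega$. Then
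$$1\le\|T_{a,b}\|=\|T_{b,a}\|\le M^{|b-a|},$$
and the upper bound also holds in the maximum norm.

For an integer interval $J=[a,b]$ put $|J|=b-a$ and define its *deficit*
$$d(J)=d(a,b)=|J|-\log_M\|T_{a,b}\|\in[0,|J|].$$
We call $J$ *$\kappa$-slow* if $d(J)>\kappa|J|$.

If $u,u'$ solve the recurrence with coefficients $v,v'$, the Wronskian $W_j=u_ju'_{j-1}-u'_ju_{j-1}$ satisfies
$$W_{j+1}-W_j=(v_j-v'_j)u_ju'_j.\tag{2.1}$$

Let $s(T)$ be a most contracted unit vector of $T$, and write $w\wedge w'=\det(w,w')$. For unit vectors $w,w'$,
$$\|T\|\,|w\wedge s(T)|\le\|Tw\|\le\|Tw'\|+\|T\|\,|w\wedge w'|.\tag{2.2}$$
Applying $T_{a,b}$ to $T_{k,a}s(T_{k,a})$ gives
$$\|T_{a,b}\|\ge\|T_{k,a}\|\,\|T_{k,b}\|\,|s(T_{k,a})\wedge s(T_{k,b})|.\tag{2.3}$$

**Lemma 2.1.** Let $T_j=T_{i,i+j}$ for all $j$, or $T_j=T_{i,i-j}$ for all $j$, and let $s_j=s(T_j)$. Suppose $\kappa\le1/10$ and $\|T_j\|\ge M^{(1-\kappa)j}$ for $n\le j\le N$. Then, for these $j$,
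$$|s_j\wedge s_N|\le M^{1-2(1-\kappa)j},\qquad\|T_js_N\|\le M^{1-(1-2\kappa)j}.$$

*Proof.* By (2.2), $|s_j\wedge s_{j+1}|\le\|T_{j+1}s_j\|/\|T_{j+1}\|\le M^{\kappa-2(1-\kappa)j}$. Summing gives $|s_j\wedge s_N|\le2M^{\kappa-2(1-\kappa)j}$. Now use (2.2) again. ∎

**Lemma 2.2.** Let $0<c\le 1$. Let $(u_l)_{0\le l\le n}$ be a solution with $u_0=1$ and $|u_l|\le M^{-cl}$. Let $\tilde v_l\in\mathbb C$ satisfy
$$\rho:=\sum_{0<l<n}M^{(1-c)l-1}|\tilde v_l-v_l|\le\tfrac14 .$$
Let $\tilde u$ solve the recurrence with coefficients $\tilde v$ and agree with $u$ at $n-1$ and $n$. Then $|\tilde u_l-u_l|\le4\rho M^{-cl}$ for $0\le l\le n$.

*Proof.* Let $p$ be the solution with $p_0=0$, $p_1=1$, so $|p_k|\le M^{k-1}$. Variation of constants gives
$$\tilde u_l=u_l+\sum_{l<k<n}(u_lp_k-p_lu_k)(\tilde v_k-v_k)\tilde u_k,$$
and $|u_lp_k-p_lu_k|\le2M^{k-1-cl}$. With $B=\max_lM^{cl}|\tilde u_l|$ we get $M^{cl}|\tilde u_l-u_l|\le2\rho B$. Hence $B\le2$, and the claim follows. ∎

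## 3. Cancellations are rare

Put $\delta=10^{-5}$. An *$n$-tent at $e$* is a solution with $u_e=1$ whose values at $e\pm n$ and $e\pm(n+1)$ have modulus at most $M^{-(1-\delta)n}$.

**Proposition 3.1.** For $n\ge10^5$ and every $e$, the probability that there is an $n$-tent at $e$ is at most $M^{-n/3000}$.

By shifting $\omega$ we take $e=0$. Fix $q_0$ and use $x=q_1$ as the variable, so that $q_{-1}=\text{const}-x$. Iterating without reduction modulo $2\pi$ makes every $q_l$ an entire function of $x$.

We call $(q_l)_{l\ge0}$ and $(q_{-l})_{l\ge0}$ the two *arms*, and index each outward from $0$. On either arm let $t$ be the solution with $t_0=0$, $t_1=1$. Then $\partial_xq_l=\pm t_l$. Put $\gamma=0.99$. For an index $j\ge2$ and a solution $u$, consider the conditions

- **(G1)** $|t_l|\le M^{-\gamma(j-l)}|t_j|$ for $0\le l\le j$;
- **(G2)** $|v_j|\ge M^\gamma/2$ and $|u_{j+1}|\le M^{-\gamma}|u_j|$.

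**Lemma 3.2.** Suppose (G1) holds on one arm at a real point $x_*$. Put $L=|t_j(x_*)|$ and $\xi=L(x-x_*)$. There are a polynomial $P$ of degree at most three and a function
$$D(\xi)=2+K\big[(1+4b\xi)\cos(\alpha+\xi)-b\xi^2\sin(\alpha+\xi)\big],\tag{3.1}$$
with $\alpha=\pm q_j(x_*)$, $b$ real and $|b|\le M^{-0.97}$, that have the following property. If $\xi\in[-2,2]$ and a solution with $u_0=1$ satisfies (G2) at $\xi$, then
$$L^2u_1=P(\xi)+1/D(\xi)+O(M^{-2.8}).$$

*Proof.* We regard everything as a function of $\xi$. Let $\Delta_k$ be the complex disc $|\xi|\le M^{0.97k}$. For $1\le k\le j$, the *$k$-th system* has coefficients $v_l(\xi)$ for $l\le j-k$ and $v_l(0)$ for $l>j-k$. Let $t^{(k)}$ be its solution with initial values $0,1$. We claim that on $\Delta_k$, for $1\le k<j$,
$$|q_{j-k}(\xi)-q_{j-k}(0)|\le2M^{-\gamma k}|\xi|,\qquad|t^{(k)}_l-t_l(0)|\le\tfrac12LM^{-\gamma(j-l)}\quad(0\le l\le j).\tag{3.2}$$

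The first bound holds for $k=j-1$ by (G1), since $q_1$ is affine. Suppose it holds for all $k'\ge k$. On $\Delta_k$ these displacements are at most $1$, so
$$|v_{j-k'}(\xi)-v_{j-k'}(0)|\le4M^{1-\gamma k'}|\xi|.$$
Apply Lemma 2.2 to the reversed solution $t_{j-l}(0)/t_j(0)$. Here $\rho\le8M^{-0.98k}|\xi|=o(1)$, which gives the second bound for $k$. Since $t^{(k)}_{j-k+1}=t_{j-k+1}(\xi)$, integration gives the first bound for $k-1$. This proves (3.2).

Taking $k=1$ gives $|t_j(\xi)/t_j(0)-1|\le1/2$ on $\Delta_1$. By Cauchy's estimates, for $|\xi|\le2$,
$$t_j(\xi)/t_j(0)=1+2b\xi+O(M^{-1.94}),\qquad q_j(\xi)=q_j(0)\pm(\xi+b\xi^2)+O(M^{-1.94}),$$
with $b$ as stated. Therefore
$$(t_j/L)^2v_j=D(\xi)+O(M^{-0.94}).\tag{3.3}$$

Let $r^{(k)}$ solve the $k$-th system with $r_0^{(k)}=1$ and $r_j^{(k)}=0$. It is holomorphic on $\Delta_k$, and $r^{(k)}_{j-1}=1/t^{(k)}_j$. The $k$-th and $(k+1)$-th systems differ only at $j-k$, and both are unperturbed beyond that index. So $r^{(k)}_{j-k}$ and $r^{(k+1)}_{j-k}$ are bounded by $2M^{k-1}/L$, and (2.1) gives
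$$L^2|r_1^{(k)}-r_1^{(k+1)}|\le16M^{2k-1}\quad\text{on }\Delta_k.$$
For $|\xi|\le2$, the function $L^2(r_1^{(k)}-r_1^{(k+1)})$ therefore differs from its cubic Taylor polynomial by $O(M^{2k-1-3.88k})$. Since $r_1^{(j)}$ is constant, summing over $k$ gives $L^2r_1^{(1)}=P(\xi)+O(M^{-2.88})$.

Finally, $u_1-r_1^{(1)}=u_j/t_j$, and $u_jt_{j+1}-u_{j+1}t_j=1$. Hence
$$u_1-r_1^{(1)}=\frac1{t_j^2\,(v_j-t_{j-1}/t_j-u_{j+1}/u_j)}.$$
Both ratios in the denominator are $O(M^{-\gamma})$. The lemma follows from (3.3) and $|v_j|\ge M^\gamma/2$. ∎

**Lemma 3.3.** Suppose that at $x_*$ indices $j_\pm$ on the two arms satisfy (G1) and $|v_{j_\pm}|\ge M^\gamma/2$. Suppose the corresponding numbers $L_\pm$ have ratio in $[M^{-1/2},M^{1/2}]$. Put $\xi=\max(L_+,L_-)(x-x_*)$. Let $\Sigma$ be the set of $\xi\in[-2,2]$ at which some solution with $u_0=1$ satisfies (G2) at $j_\pm$ on both arms. Then the $M^{-0.3}$-neighbourhood of $\Sigma$ has length at most $M^{-1/250}$.

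*Proof.* By symmetry assume $\mu=L_-/L_+\le1$. Let $D_\pm$ be given by Lemma 3.2, and put $D=D_+$ and $E(\xi)=D_-(\mu\xi)$. The first values of $u$ on the two arms add up to the constant $v_0$. So there is a polynomial $P$ of degree at most three with $P+\mu^2/D+1/E=O(M^{-2.8})$ on $\Sigma$. Thus
$$F:=PDE+\mu^2E+D=O(M^{-0.8})\quad\text{on }\Sigma.\tag{3.4}$$

The function $F$ is a combination of terms $\xi^ae^{i\lambda\xi}$ with $a\le7$ and $\lambda\in\{0,\pm1\}+\mu\{0,\pm1\}$. It therefore solves a monic constant-coefficient differential equation of order $72$ with characteristic roots in $i[-2,2]$. Write $\|\cdot\|$ for the supremum on $[-20,20]$. Then
$$\|F'\|\le C\|F\|,\qquad\operatorname{Leb}\{|\xi|\le 20:|F(\xi)|<\tau\|F\|\}\le C\tau^{1/71}.\tag{3.5}$$
The first bound follows from compactness of the set of such equations with unit initial data. The second is the Turán–Nazarov inequality [Na]: a sum $p$ of $n$ exponentials with real frequencies satisfies $\sup_I|p|\le(C|I|/|X|)^{n-1}\sup_X|p|$ for every measurable subset $X$ of an interval $I$. Repeated roots are covered by passing to a limit.

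It suffices to prove $\|F\|\ge M^{-1/2}$. Indeed, (3.4) and (3.5) then give $|F|\le CM^{-0.3}\|F\|$ on the neighbourhood in question, so its length is $O(M^{-0.3/71})$.

We first locate the bounded zeros of a function of the form (3.1). Let $x_k=x_0+k\pi$ be the zeros of $\cos(\alpha+\xi)$, with alternating slopes $\epsilon_k=\pm1$. On bounded intervals $D/K$ is $O(M^{-0.97})$-close to this cosine in $C^1$. Its zeros are therefore simple, and Taylor expansion gives
$$\xi_k=x_k-bx_k^2-2\epsilon_k/K+O(M^{-1.94}).$$
The third difference removes the terms that are polynomial in $k$:
$$\xi_3-3\xi_2+3\xi_1-\xi_0=\frac{16}K\operatorname{sgn}D'(\xi_0)+O(M^{-1.94}).\tag{3.6}$$
This is where the term $2q$ in $\phi$ is used.

Suppose $\|F\|<M^{-1/2}$, and take four consecutive zeros $\xi_0,\dots,\xi_3\in[0,13]$ of $D$. At these points $|E|\le\mu^{-2}M^{-1/2}\le M^{1/2}$, so $\cos(\alpha_-+\mu\xi_k)=O(M^{-1/2})$. Hence $\mu$ is within $O(M^{-1/2})$ of $0$ or $1$. The first case gives $\cos\alpha_-=O(M^{-1/2})$, contradicting $|v_{j_-}|\ge M^\gamma/2$.

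So $\mu=1-o(1)$ and $E(\xi_k)=O(M^{-1/2})$. The points $\mu\xi_k$ are then within $O(M^{-3/2})$ of four consecutive zeros of $D_-$. Applying (3.6) to both $D_+$ and $D_-$ shows that $D'(\xi_0)$ and $E'(\xi_0)$ have the same sign. Both have modulus $(1+o(1))K$.

On $[\xi_0+1,\xi_0+2]$ we have $|D|,|E|\ge K/2$, so $P=O(1/K)$ there. As $\deg P\le3$, also $P(\xi_0)=O(1/K)$. Consequently
$$|F'(\xi_0)|=|(PD'E+\mu^2E'+D')(\xi_0)|=(2+o(1))K,$$
which contradicts (3.5). ∎

*Proof of Proposition 3.1.* Let $u$ be an $n$-tent. On each arm put
$$\tau_j=\log_M\max(|t_j|,|t_{j-1}|),\qquad\nu_j=-\log_M\max(|u_j|,|u_{j-1}|)\qquad(1\le j\le n+1).$$
Both sequences have increments at most $1$. Both have total increase at least $(1-\delta)n-1$; for $\tau$ this follows from $u_nt_{n+1}-u_{n+1}t_n=1$.

Call $j\in[2,n-1]$ *good* if $\tau_j-\tau_l\ge\gamma(j-l)$ for all $1\le l<j$, and also $\tau_{j+1}-\tau_j\ge\gamma$ and $\nu_{j+2}-\nu_{j+1}\ge\gamma$. A good index satisfies (G1), (G2) and $|t_j|=M^{\tau_j}$.

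Each of the three conditions fails at most $100(\delta n+1)$ times. For the last two this is Markov's inequality. For the first it is Pliss's argument: the running maximum of $\tau_j-\gamma j$ rises only at indices satisfying the condition, and by at most $0.01$ each time. So at most $n/100$ indices on each arm are not good.

For each $h\in4\mathbb Z\cap[4,n/2]$, choose $j_+$ with $|\tau^+_{j_+}-h|\le\frac12$. Then choose $j_-$ with $|\tau^-_{j_-}-\tau^+_{j_+}|\le\frac12$. Different values of $h$ give different indices on each arm. Hence we can keep $r=\lceil n/10\rceil$ pairs of good indices, and these indices increase with $h$.

For the $k$-th pair, let $\ell_k$ be the power of two with $\ell_k\le\max(L_+,L_-)<2\ell_k$. Then $\ell_{k+1}\ge M\ell_k$. Call the list of pairs and numbers $\ell_k$ the *pattern* of the tent. There are at most $4^n\binom{\lceil n\log_2M\rceil}{r}\le(C\log M)^n$ patterns.

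Fix a pattern, and let $X$ be the set of $x\in[0,2\pi]$ that have a tent with this pattern. Take an interval of length $1/\ell_k$ containing a point $x_*\in X$, and divide it into intervals of length $1/\ell_{k+1}$. By Lemma 3.3, the proportion of these that meet $X$ is at most $M^{-1/250}$. So $X$ has outer measure at most $8M^{-(r-1)/250}$. Summing over patterns and integrating over $q_0$ proves the proposition. ∎

Without tents, concatenation increases deficits by at most a constant factor.

**Lemma 3.4.** Let $a\le k\le b$ and $\ell\ge10^5$. If there is no $n$-tent with $n\ge\ell$ at any point of $[a,b]$, then
$$d(a,b)\le10^6\max\{d(a,k),\,d(k,b),\,\ell\}.$$

*Proof.* Let $B$ be the maximum, and suppose $d(a,b)>10^6B$. Put $y=d(a,b)-d(a,k)-d(k,b)$, $s_-=s(T_{k,a})$ and $s_+=s(T_{k,b})$. Submultiplicativity gives $y\le2\min(k-a,b-k)$, and (2.3) gives $|s_+\wedge s_-|\le M^{-y}$. For $0\le j\le y/2$,
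$$\|T_{k,k+j}s_+\|\le M^{b-k-j}/\|T_{k,b}\|\le M^{B-j}.$$
Likewise $\|T_{k,k-j}s_-\|\le M^{B-j}$, so $\|T_{k,k-j}s_+\|\le2M^{B-j}$ by (2.2).

Let $u$ be the solution with $(u_k,u_{k-1})=s_+$. Choose $e\in\{k-1,k\}$ with $|u_e|\ge\frac12$, and put $n=\lfloor y/2\rfloor-2\ge4\cdot10^5B$. At $e\pm n$ and $e\pm(n+1)$ we have $|u/u_e|\le M^{B+2-n}\le M^{-(1-\delta)n}$. This is an $n$-tent, a contradiction. ∎

## 4. Short-time estimates

Fix the absolute constants
$$\zeta=10^{-20},\quad\eta=\frac\zeta{10},\quad\theta=\frac\eta{10},\quad R=\frac5\theta,\quad n_1=\frac{4R}\eta,\quad n_2=\frac{20R(4n_1+1)}\eta,\quad n_3=\frac{2n_2}\zeta.$$
A site $i\in\mathbb Z$ is

- *weak* if $|v_i|<M^{1-\theta}$;
- *clean* if $[i-2n_1,i+2n_1]$ contains no weak site;
- *crowded* if $[i-2n_2,i+2n_2]$ contains at least $R$ weak sites;
- *resonant* if $|v_iv_{i-1}|<100$.

If a block of $n_2$ consecutive sites contains a site that is not crowded, then at most $R(4n_1+1)$ of its sites are not clean. Thus:
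$$\text{among any $n_2$ consecutive sites, at most $\eta n_2/20$ are neither clean nor crowded.}\tag{4.1}$$

Since $q_i$ and $q_{i-1}$ are independent and uniform,
$$\mathbb P(|v_i|<t)\le\frac{Ct}K\quad(t>0),\qquad\mathbb P(|v_iv_{i-1}|<t)\le\frac{Ct\log K}{K^2}\quad(t\ge1).\tag{4.2}$$

**Lemma 4.1.** There is an absolute $C_0\ge1$ with the following property. Let $A\ge4$ and $a<b$, fix $w$ sites in $(a,b)$, and let $X\subset\mathbb T^2$ be Borel. Consider the event that $(q_a,q_b)\in X$, that $|v_l|\ge A$ for $a<l<b$, and that the $w$ given sites are weak. Its probability is at most
$$C_0^{\,b-a}(A^{-1}+M^{-\theta})^w\,m(X).$$

*Proof.* For $V=A,2A,4A,\dots$ up to $M$, divide $\{q:V\le|\phi'(q)|<2V\}$ into $O(1+V^2/K)$ arcs of length at most $1/(2V)$. Prescribe such an arc, with parameter $V_l$, for each $q_l$ with $a<l<b$.

On the resulting set, the map $(q_a,q_{a+1})\mapsto(q_a,q_b)$ is injective. To see this, let $x_l$ be the differences between two orbits with the same image, measured within the arcs. Then $x_a=x_b=0$, and $\bar v_lx_l-x_{l-1}-x_{l+1}\in2\pi\mathbb Z$ with $V_l\le|\bar v_l|\le2V_l$. This expression has modulus less than $2$, so it vanishes. Considering the largest $|x_l|$ gives $x=0$.

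The Jacobian of the map has modulus at least $\prod(|v_l|-1)\ge\prod V_l/2$. So this choice of arcs contributes at most $m(X)\prod2/V_l$. The sum of $2/V$ over all arcs is $O(1)$. Over the arcs with $V\le M^{1-\theta}$ it is $O(A^{-1}+M^{-\theta})$. ∎

**Lemma 4.2.**

(a) A given interval of length at most $n_3$ contains $R$ weak sites with probability at most $CK^{-3/2}$. In particular, a given site is crowded with probability at most $CK^{-3/2}$.

(b) If $n_1\le|J|\le n_3$, then $J$ is $\eta$-slow with probability at most $CK^{-3/2}$.

(c) For every $n\ge1$, the probability that $[i-n,i+n]$ has no clean site is at most $C(K^{-2}+2^{-n})$.

*Proof.* (a) Take $A=K^{1/4}$. If two sites of the interval have $|v|<A$, apply Lemma 4.1 to two successive such sites, with $m(X)\le CK^{-3/2}$. Otherwise some run of sites with $|v|\ge A$ contains at least $(R-1)/2\ge2/\theta$ weak sites. Lemma 4.1 with $X=\mathbb T^2$ then gives $CK^{-2}$. There are boundedly many choices of sites.

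(b) Let $J=[a,b]$. By (a) and (4.2), we may assume that $J$ has no resonant site and fewer than $R$ weak sites. In particular $|v_l|\ge1/M$ on $J$.

For the solution with $(u_a,u_{a-1})=(1,0)$, the ratios $r_l=u_{l+1}/u_l$ satisfy $r_a=v_a$ and $r_l=v_l-1/r_{l-1}$. As in Worpitzky's theorem on continued fractions, induction gives $|r_l|\ge|v_l|/2$. Hence $d(J)\le2\theta|J|+2R\le\eta|J|$.

(c) Take the constant $A=2(4C_0)^{4n_1+1}$. On the event in question, any $4n_1+1$ consecutive sites of $[i-n,i+n]$ include a weak one. For $[a,b]\subset[i-n,i+n]$, intersect the event with the conditions that $|v_l|\ge A$ on $(a,b)$ and $(q_a,q_b)\in X$. Summing Lemma 4.1 over the possible sets of weak sites bounds the probability by
$$(2C_0)^{b-a}(2/A)^{\lfloor(b-a-1)/(4n_1+1)\rfloor}m(X)\le C\,2^{-(b-a)}m(X).$$

If both $[i-n,i]$ and $(i,i+n]$ contain a site with $|v|<A$, let $a\le i<b$ be the nearest ones. Then $m(X)\le CK^{-2}$, and the sum over $a,b$ is $O(K^{-2})$. Otherwise take $[a,b]=[i-n,i]$ or $[i,i+n]$, with $X=\mathbb T^2$. ∎

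## 5. Decoupling the past from the future

Put $c=1-3\eta$. Let $S_i^n(A)$ be the event that some solution, called a *witness*, satisfies
$$u_{i-1}=1,\qquad|u_{i-1+j}|\le AM^{-cj}\quad(1\le j\le n).$$
Let $U^n_i(A)$ be its time reversal: $u_i=1$ and $|u_{i-j}|\le AM^{-cj}$ for $1\le j\le n$. These events are closed and decrease with $n$.

The site $i$ is *forward $N$-regular* on $S_i^N(1)$ and *backward $N$-regular* on $U_i^N(1)$. It is *$N$-irregular* if it is neither. Define two random subsets of $\mathbb Z$:

- $\mathcal D_N$ is the set of sites that are clean and $N$-irregular;
- $Y_\kappa(n,N)$ is the union of all $\kappa$-slow intervals $J$ with $n\le|J|\le N$.

In the proofs of this section we take $i=1$ and drop the subscript. We regard events as periodic subsets of the plane with coordinates $z=(q_0,q_1)$ and the maximum norm.

**Lemma 5.1.** There is a function $\sigma$ on the plane, with supremum norm and Lipschitz constant $o(1)$, with the following property. Call the integral curves of $dq_1/dq_0=\sigma$ over $|q_0|\le4$ *forward leaves*. For every $n\ge1$ and $A\le1$, a forward leaf that meets $S^n(A)$ is contained in $S^n(A+\frac14)$. Along such a leaf,
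$$|dq_j/dq_0|\le10M^{(1-2c)j}\qquad(1\le j\le n).\tag{5.1}$$

*Proof.* Consider all triples $(z,n,u)$ in which $u$ witnesses $z\in S^n(2)$. Put $\tau_n=8M^{-c(2n-1)}$ and $\kappa=8M^{1-2c}$. For two triples, sum (2.1) from $1$ to $\min(n,n')-1$ and use $|v_j-v'_j|\le M^j|z-z'|$. This gives
$$|u_1-u_1'|\le\kappa|z-z'|+\max(\tau_n,\tau_{n'}).$$
As in McShane's extension theorem, define
$$\sigma(z)=\inf_{(z',n',u')}\big(u'_1+\tau_{n'}+\kappa|z-z'|\big).$$
This function is $\kappa$-Lipschitz, and $|\sigma(z)-u_1|\le\tau_n$ for every triple $(z,n,u)$. Every $z$ has a triple with $n=1$ and $u_1=0$, so $|\sigma|\le\tau_1$.

Along a leaf, $(dq_j/dq_0)_j$ is the solution with initial values $1,\sigma$. At a point of $S^n(2)$ it differs from a witness by at most $\tau_nM^{j-1}$. So (5.1) holds at such points.

Now let a leaf contain $z\in S^n(A)$. Let $I$ be the component of $z$ in the intersection of the leaf with $S^n(2)$; it is closed. For $z'\in I$, (5.1) gives $|v_j(z')-v_j(z)|\le80M^{1+(1-2c)j}$. Lemma 2.2 applies to the witness at $z$, with
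$$\rho\le80\sum_{j\ge1}M^{(2-3c)j}=o(1).$$
Thus $\tilde u/\tilde u_0$ witnesses $z'\in S^n(A+\frac14)$. That set lies in the interior of $S^n(2)$, so $I$ is also open in the leaf. Hence $I$ is the whole leaf. ∎

Time reversal gives *backward leaves*. They are graphs over $|q_1|\le4$ with the same properties for $U^n(A)$.

For $z\in[-4,4]^2$, let $(0,\pi^+(z))$ be the point of its forward leaf on the axis $q_0=0$. Let $(\pi^-(z),0)$ be the point of its backward leaf on the axis $q_1=0$. By Gronwall's inequality, $\Pi=(\pi^-,\pi^+)$ differs from the identity by a map with supremum norm and Lipschitz constant $o(1)$. Put $Q_*=[-\pi,\pi]^2$ and $I_*=[-3.5,3.5]$. Then
$$\Pi\text{ is 2-bi-Lipschitz},\qquad\Pi(Q_*)\subset I_*^2\subset\Pi([-4,4]^2).\tag{5.2}$$

**Lemma 5.2.**

(a) If $i$ is clean, then $S_i^{2n_1}(\frac14)$ holds.

(b) If $S_i^{2n_1}(\frac12)$ holds and $i\notin Y_\eta(n_1,N)$, then $S_i^N(\frac34)$ holds.

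The same statements hold for $U$.

*Proof.* (a) A nonzero solution with $u_{2n_1}=0$ satisfies $|u_{j-1}|\ge(M^{1-\theta}-1)|u_j|$ for $1\le j\le2n_1$, by downward induction. Since $1-\theta>c$, $u/u_0$ is a witness.

(b) We may assume $N>2n_1$. Let $u$ be the given witness, and let $u'$ be the solution with $(u_1',u_0')=s(T_{1,1+N})$. Lemma 2.1 gives
$$\|(u'_{j+1},u'_j)\|\le M^{-1-cj}\qquad(n_1\le j\le N).$$
Evaluating the Wronskian at the indices $2n_1-1,2n_1$ gives $|u_1'-u_1u'_0|\le M^{-3n_1}$. Hence $|u'_0|\ge\frac12$, and for $1\le j\le n_1$,
$$|u'_j/u_0'-u_j|\le2M^{j-1-3n_1}\le\tfrac14M^{-cj}.$$
So $u'/u_0'$ is the required witness. ∎

**Proposition 5.3.** For all $i$ and $N$,
$$\mathbb P(i\in\mathcal D_N)\le C\,\mathbb P\big(i\in Y_\eta(n_1,N)\big)^2 .$$

*Proof.* Put $B^+=S^{2n_1}(\frac14)\setminus S^N(1)$ and $B^-=U^{2n_1}(\frac14)\setminus U^N(1)$. The sets $X^\pm=\pi^\pm(B^\pm\cap Q_*)$ are $\sigma$-compact. By Lemma 5.2(a) and (5.2),
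$$\mathbb P(i\in\mathcal D_N)\le\mathbb P(B^+\cap B^-)\le C|X^+||X^-|.$$

Consider a forward leaf that meets $B^+$. By Lemma 5.1 it lies in $S^{2n_1}(\frac12)$. It cannot meet $S^N(\frac34)$, because it would then lie entirely in $S^N(1)$. By Lemma 5.2(b), the whole leaf lies in the event $\{i\in Y_\eta(n_1,N)\}$.

This event therefore contains $\Pi^{-1}(I_*\times X^+)$. By (5.2), $|X^+|\le C\,\mathbb P(i\in Y_\eta(n_1,N))$. The same holds for $X^-$. ∎

## 6. Induction on scales

From now on $N$ is a power of two. For a random set $X\subset\mathbb Z$ put
$$\|X\|_N=\sup_a\frac1N\,\mathbb E\,\#\big(X\cap[a,a+N)\big).$$
This is subadditive in $X$, and $\|X\|_{2N}\le\|X\|_N$.

A finite family of intervals has a subfamily with the same union that covers each point at most twice. Consequently, if $Y$ is a union of intervals $J$ with $1\le|J|\le N$, each containing at least $\rho|J|$ points of $X$, then
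$$\|Y\|_N\le12\rho^{-1}\|X\|_N.\tag{6.1}$$

Define
$$e_N=\max_{N'=1,2,4,\dots,N}\|Y_\eta(n_1,N')\|_{N'}.$$

**Lemma 6.1.** $\|\mathcal D_N\|_N\le Ce_N^2$.

*Proof.* For $\omega=0$ this is Proposition 5.3. In general we must average the squares of $p_i=\mathbb P(i\in Y_\eta(n_1,N))$. We use the classical energy inequality for Carleson sequences.

Consider dyadic blocks $Q\subset\mathbb Z$ with $\#Q\le N$. Call $Q$ *marked* if it meets an $\eta$-slow interval $J$ with $|J|\ge n_1$ and $\#Q/2<|J|\le\#Q$. Let $\alpha_Q$ be the probability that $Q$ is a maximal marked block. Then $p_i\le\sum_{Q\ni i}\alpha_Q$.

If $Q'\subset Q$ is marked, at least one sixth of the tripled block $3Q'$ lies in $Y_\eta(n_1,\#Q)$. So the union of the marked blocks in $Q$ has at most $12\,\#(Y_\eta(n_1,\#Q)\cap3Q)$ points. Taking expectations,
$$\sum_{Q'\subset Q}\alpha_{Q'}\,\#Q'\le36e_N\,\#Q.$$
For a dyadic block $Q_0$ of size $N$, two applications of this bound give
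$$\sum_{i\in Q_0}p_i^2\le2\sum_{Q\subset Q_0}\alpha_Q\sum_{Q'\subset Q}\alpha_{Q'}\,\#Q'\le2(36e_N)^2N.$$
Any $N$ consecutive sites lie in two such blocks. Now apply Proposition 5.3. ∎

Let $\mathcal T$ be the union of the intervals $[e-n,e+n]$ over all $n$-tents at $e$ with $n\ge10^5$. By Proposition 3.1,
$$\mathbb P(i\in\mathcal T)\le\sum_{n\ge10^5}(2n+1)M^{-n/3000}\le K^{-3}.\tag{6.2}$$

**Lemma 6.2.** A $\frac1{10}$-slow interval $J$ with $n_3\le|J|\le2N$ contains at least $\zeta|J|$ points of $\mathcal T$, or at least $\zeta|J|$ consecutive $N$-irregular sites.

*Proof.* Suppose neither holds. Then there is no $n$-tent at a point of $J$ with $n\ge\ell:=\zeta|J|$. Split $J$ into two intervals of length at most $N$, and let $[a,b]$ be either of them.

Let $k$ be the last backward $N$-regular site of $[a,b]$, or $k=a$ if there is none. Let $k'$ be the first forward $N$-regular site of $[k,b]$, or $k'=b$ if there is none. The sites strictly between them are $N$-irregular, so $d(k,k')\le\zeta|J|+1$. The contraction of the witnesses gives $d(a,k),d(k',b)\le3\eta|J|+3$.

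All three deficits are at most $2\zeta|J|$. Apply Lemma 3.4 twice in each half, and once more to join the halves. This gives $d(J)\le2\cdot10^{18}\zeta|J|<|J|/10$, a contradiction. ∎

The next lemma passes from the threshold $\frac1{10}$ back to $\eta$, which closes the induction.

**Lemma 6.3.** An $\eta$-slow interval $J$ with $n_3\le|J|\le N$ contains at least $0.3\eta|J|$ sites that are crowded or lie in $Y_{1/10}(n_1,N)$.

*Proof.* Call $i$ a *cut* if it is clean and not in $Y_{1/10}(n_1,N)$. At a cut, $\|T_{i,i\pm j}\|\ge M^{0.9j}$ for all $1\le j\le N$; for $j<n_1$ this follows from cleanness.

By (2.2), the directions $s(T_{i,i+1})$ and $s(T_{i,i-1})$ are $o(1)$-close to the two different coordinate axes. By Lemma 2.1, so are $s(T_{i,i+j})$ and $s(T_{i,i-j})$ for all $j\le N$. Hence (2.3) gives
$$d(a,b)\le d(a,i)+d(i,b)+\log_M2\qquad\text{whenever }i\in[a,b]\subset J.$$

Split $J$ at all its cuts, and let $k$ be the number of its sites that are not cuts. A unit interval between two cuts has deficit at most $\theta$. The other pieces have total length at most $2k$. So $\eta|J|<d(J)\le2\theta|J|+2k$, which gives $k\ge0.4\eta|J|$. By (4.1), at most $0.1\eta|J|$ sites of $J$ are neither clean nor crowded. ∎

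Put $k_1=\lceil2\log_2K\rceil$ and $k_2=8k_1/\zeta$. Both are $O(\log K)$.

**Proposition 6.4.** For all $N$,
$$e_N\le CK^{-3/2},\qquad\|\mathcal D_N\|_N\le CK^{-3},\qquad\|Y_{1/10}(k_2,N)\|_N\le CK^{-2}.$$

*Proof.* By (4.1), any $n_2$ consecutive $N$-irregular sites include a crowded site or a site of $\mathcal D_N$. Combine this with Lemma 6.2 and (6.1). Using Lemmas 4.2(a) and 6.1 and the bound (6.2), we obtain
$$\|Y_{1/10}(n_3,2N)\|_{2N}\le C(K^{-3/2}+e_N^2).$$
By Lemma 4.2(b), a given site lies in $Y_\eta(n_1,n_3)$ with probability at most $CK^{-3/2}$, and this set contains $Y_{1/10}(n_1,n_3)$. Lemma 6.3 at scale $2N$ and (6.1) now give
$$\|Y_\eta(n_1,2N)\|_{2N}\le C_1(K^{-3/2}+e_N^2),$$
with $C_1$ absolute. Since $e_1=0$, induction yields $e_N\le2C_1K^{-3/2}$ for all $N$, provided $4C_1^2K^{-3/2}\le1$. Lemma 6.1 gives the second bound.

For the third, let $Z$ be the set of sites with no clean site within distance $k_1$. Let $Z'$ be the $k_1$-neighbourhood of $\mathcal D_N$. Lemma 4.2(c) and the second bound give
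$$\|Z\cup Z'\|_N\le CK^{-2}+Ck_1K^{-3}\le CK^{-2}.$$
In a run of at least $8k_1$ consecutive $N$-irregular sites, all but at most $2k_1$ lie in $Z\cup Z'$. By Lemma 6.2, a $\frac1{10}$-slow interval $J$ with $k_2\le|J|\le N$ therefore contains at least $\zeta|J|/2$ points of $Z\cup Z'\cup\mathcal T$. Apply (6.1). ∎

## 7. Proof of Theorem B

Let $n\ge k_2$, and choose a power of two $N\in[n,2n)$. If $[0,n]$ is $\frac1{10}$-slow, it lies in $Y_{1/10}(k_2,N)$. So Proposition 6.4 gives (1.1).

For (1.2), fix an orbit. Choose a unit vector $w$ with $|w\wedge s(T_{0,j})|\ge1/(4j^2)$ for all $j\ge1$. This is possible because the excluded angles have total measure at most $\sum\pi/(4j^2)<\pi$. Let $\mathbf u_j=(u_j,u_{j-1})=T_{0,j}w$. By (2.2),
$$\|T_{0,j}\|/(4j^2)\le\|\mathbf u_j\|\le\|T_{0,j}\|.\tag{7.1}$$

Call $i\in[k_2,n)$ *nice* if $i\notin Y_{1/10}(k_2,N)$ and no site within distance $k_2$ of $i$ is resonant. Let $B$ be the number of sites of $[0,n)$ that are not nice. By Proposition 6.4 and (4.2),
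$$\mathbb EB\le C\log K+CnK^{-2}\log^2K.\tag{7.2}$$

Let $i$ be nice. By (2.2) and (7.1), the sine of the angle between $\mathbf u_i$ and $s(T_{i,0})$ is at most $4i^2M^{-1.8i}$. Lemma 2.1 and (2.2) then give
$$\frac{\|\mathbf u_{i-k_2}\|}{\|\mathbf u_i\|}\le M^{1-0.8k_2}+4i^2M^{k_2-1.8i}\le M^{-10}.\tag{7.3}$$

In the nonresonant window around $i$, put $y_l=|v_l|^{1/2}|u_l|$ and $a_l=|v_lv_{l-1}|^{-1/2}\le\frac1{10}$. Here $M^{-1}\le|v_l|\le M$. The recurrence gives $y_l\le a_{l+1}y_{l+1}+a_ly_{l-1}$. Therefore
$$y_l\ge y_{l-1}\quad\Longrightarrow\quad y_{l+1}\ge0.9\,y_l/a_{l+1}\ge y_l.$$
By (7.3), $y$ cannot decrease throughout $[i-k_2,i-1]$. Hence $y_{i-1}\ge y_{i-2}$, and so $y_{i+1}\ge y_i\ge0.9\,y_{i-1}/a_i$. This gives $|u_{i-1}/(v_iu_i)|\le a_i^2/0.9$, and thus
$$\log|u_{i+1}/u_i|=\log|v_i|+O(a_i^2).$$
It also gives $|u_{i-1}|\le M|u_i|$ and $|u_i|\le M|u_{i+1}|$.

Sum this identity over each maximal run of nice sites. There are at most $B+1$ runs. At the ends of a run, replacing $|u_i|$ by $\|\mathbf u_i\|$ costs $O(\log K)$. At every other site, $\log\|\mathbf u_i\|$ changes by at most $\log M$. With (7.1) we get
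$$\Big|\log\|T_{0,n}\|-\sum_{i=0}^{n-1}\log|v_i|\Big|\le C\log n+C(B+1)\log K+C\sum_{i=0}^{n-1}\Big(\min\Big\{1,\frac1{|v_iv_{i-1}|}\Big\}+\log^+\frac1{M|v_i|}\Big).$$
By (4.2), each term of the last sum has expectation $O(K^{-2}\log^2K)$.

Finally, $|2+K\cos q|=\frac K2|z^2+\frac4Kz+1|$ for $z=e^{iq}$, and both roots of this quadratic lie on the unit circle. Jensen's formula gives $\mathbb E\log|v_i|=\log(K/2)$. Taking expectations and using (7.2) proves (1.2). ∎

## 8. Proof of Theorem A

Now $\omega=0$, so probabilities do not depend on the site. We use two theorems of Pesin [Pe] on smooth area-preserving surface diffeomorphisms.

- The entropy $h_m$ is the integral of the top Lyapunov exponent.
- An ergodic component of positive area with nonzero exponents splits into finitely many cyclically permuted pieces, on each of which the return map is Bernoulli.

**The ergodic component.** Put $S=\bigcap_NS_1^N(1)$ and $U=\bigcap_NU_1^N(1)$, regarded as subsets of the torus. A site is clean with probability $1-o(1)$, by (4.2). Lemma 5.2 and Proposition 6.4 therefore give $m(S),m(U)=1-o(1)$. Define
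$$\Lambda_K=\bigcup_{j\in\mathbb Z}f^j(S\cup U).$$

We apply Hopf's argument. Fix $r\ge1$ and a continuous function $\psi$. Let $\psi^\pm$ be the upper limits of its forward and backward Birkhoff averages under $f^r$. They agree almost everywhere. By (5.1), $\psi^+$ is constant on each forward leaf that meets $S$. Likewise $\psi^-$ is constant on each backward leaf that meets $U$.

These constants define functions $g^+$ on $X^+=\pi^+(S\cap Q_*)$ and $g^-$ on $X^-=\pi^-(U\cap Q_*)$. Both sets have positive length. By (5.2), $g^-(b)=g^+(a)$ for almost every $(b,a)\in X^-\times X^+$. So $g^+$ and $g^-$ equal one common constant almost everywhere. By (5.2) again, $\psi^+$ is almost everywhere constant on $S\cup U$.

The functions $\psi^+$ are dense among the $f^r$-invariant functions in $L^2$. Hence every such function is almost everywhere constant on $S\cup U$, and therefore on each $f^j(S\cup U)$. These sets have area greater than $\frac12$, so the constants agree.

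Thus every power of $f$ is ergodic on $\Lambda_K$. The top exponent is positive on $S$, and hence almost everywhere on $\Lambda_K$. By Pesin's theorem, $f|_{\Lambda_K}$ is Bernoulli.

**Its area.** On an orbit outside $\Lambda_K$, every clean site belongs to $\mathcal D_N$ for all large $N$. The sets $\mathcal D_N$ increase with $N$. By Lemma 4.2(c) and Proposition 6.4,
$$1-m(\Lambda_K)\le\mathbb P\big([-k_1,k_1]\text{ has no clean site}\big)+(2k_1+1)\,CK^{-3}\le CK^{-2}.$$
This proves part 1.

**Entropy and exponent.** Letting $n\to\infty$ in (1.2) and using Pesin's formula gives the estimate for $h_m(f)$. The exponent lies in $[0,\log M]$ almost everywhere and is constant on $\Lambda_K$. By part 1, this constant differs from $h_m(f)$ by $O(K^{-2}\log K)$. This proves part 2.

**Optimality.** We use Chirikov's accelerator islands. Let $K=\sqrt{4\pi^2n^2+1}$, and choose $q_*$ with $K\sin q_*=2\pi n$ and $K\cos q_*=-1$. Then $(q_*,q_*)$ is a fixed point of $f$. In the variable $X=K(q-q_*)$, the recurrence converges as $n\to\infty$, uniformly on complex compact sets, to the area-preserving Hénon recurrence
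$$X_{j+1}+X_{j-1}=X_j-\tfrac12X_j^2 .$$

The eigenvalues at the origin are $e^{\pm i\pi/3}$ for every $n$, so there is no resonance of order at most four. Substituting
$$X_j=2a\cos j\Omega-a^2+\tfrac12a^2\cos2j\Omega+O(a^3)$$
in the limit recurrence gives $2\cos\Omega=1+\frac34a^2+O(a^3)$. So the first Birkhoff coefficient is nonzero.

Moser's twist theorem [SM, §§32–34] therefore applies uniformly for large $n$. It gives an invariant disc whose area in the variable $X$ is bounded above and below. Thus $f$ has an invariant disc of area comparable to $K^{-2}$. Since $\Lambda_K$ is ergodic and has larger area, it meets this disc in a null set. This proves part 3. ∎

## References

[BXY] A. Blumenthal, J. Xue, L.-S. Young, *Lyapunov exponents for random perturbations of some area-preserving maps including the standard map*, Ann. of Math. 185 (2017), 285–310.

[Ch] B. V. Chirikov, *A universal instability of many-dimensional oscillator systems*, Phys. Rep. 52 (1979), 263–379.

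[Du] P. Duarte, *Plenty of elliptic islands for the standard family of area preserving maps*, Ann. Inst. H. Poincaré Anal. Non Linéaire 11 (1994), 359–409.

[Go] A. Gorodetski, *On stochastic sea of the standard map*, Comm. Math. Phys. 309 (2012), 155–192.

[Na] F. L. Nazarov, *Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type*, St. Petersburg Math. J. 5 (1994), 663–717.

[OA] OpenAI, *Positive metric entropy for the standard map at large parameters*, preprint, 23 September 2026, github.com/openai/math.

[Pe] Ya. B. Pesin, *Characteristic Lyapunov exponents and smooth ergodic theory*, Russian Math. Surveys 32:4 (1977), 55–114.

[Sl] S. Slijepčević, *Positivity of metric entropy of the standard map at large parameters*, arXiv:2611.09361.

[SM] C. L. Siegel, J. K. Moser, *Lectures on Celestial Mechanics*, Springer, 1971.

[Te] G. Tenaglia, *Abundance of typical horseshoes for the random standard map*, arXiv:2609.12908.
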